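\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent Proof. \quad}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{One-component plasma with touching holes and the Tracy--Widom distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At coupling $\beta=2$, the free energy of the two-dimensional one-component plasma is known through its constant term when the droplet is connected and bounded by disjoint analytic Jordan curves. We remove the requirement that these curves be disjoint and simple. For a general real-analytic potential whose holes touch one another, or themselves, at any number of points and to any order, each point of contact is shown to multiply the partition function by a universal factor. For an ordinary tangency the factor is the GUE Tracy--Widom distribution function at $0$, and the rest of that function appears when the charge is varied through the critical window. As an application, the expansion of Fischmann and Forrester for the spherical annulus is extended to the complement of any finite packing of spherical caps.
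\end{abstract}

\section{Introduction}

In the two-dimensional one-component plasma, $N$ unit charges repel logarithmically and are held together by a fixed background. For large $N$ they fill a compact set, called the droplet. At inverse temperature $\beta=2$ they form a determinantal process, which for special backgrounds is the spectrum of a random matrix. Physical arguments predict that the free energy $-\log Z_N$ detects the shape of the droplet. It should contain the term $\frac{\chi}{12}\log N$, where $\chi$ is the Euler characteristic \cite{JMP}, and a constant term built from conformal data \cite{ZW}.

The first tests were on rotationally symmetric models. Fischmann and Forrester \cite{FF} took the sphere with two antipodal caps removed, realized the plasma by a random matrix, and expanded its free energy through the constant term. General radial potentials were treated in \cite{BKS}, and particular non-radial ones in \cite{BSY,BYY,Ro}. Recently Byun, Hedenmalm, Wennman and Yoo \cite{BHWY} proved the prediction for general real-analytic potentials, provided that the droplet is connected and that its boundary consists of disjoint analytic Jordan curves.

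This last hypothesis fails at the moment when a neck of the droplet pinches off. By Sakai's theorem \cite{Sa} the boundary can have two kinds of singularity, double points and cusps, and a pinched neck is a double point. Painlev\'e transcendents are expected there \cite[Remark 1.1]{BHWY}, as in the merging of two cuts of a Hermitian matrix model \cite{BI}. In two dimensions the evidence comes from solvable examples. For the Ginibre potential with one point charge, Painlev\'e II governs the orthogonal polynomials at the transition \cite{BBLM}, and Byun, Seo and Yang \cite{BSY} found the Tracy--Widom distribution in the partition function, using a duality with the Laguerre ensemble. A parallel duality holds for two charges on the sphere \cite{BFL}.

Our aim is to settle the case of double points for general potentials, where no duality is available. Let $\mathcal E_N[Q]$ denote the expansion of \cite{BHWY}, through its constant term, for a potential $Q$. We prove that for a connected droplet without cusps
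\begin{equation}\label{main}
\log Z_N[Q]=\mathcal E_N[Q]+\sum_{\omega}\log F_{k_\omega}(0)+O\big(N^{-1/(2k_*+1)}\big).
\end{equation}
The sum runs over the double points $\omega$. The width of the droplet vanishes at $\omega$ to order $2k_\omega$, and $k_*=\max k_\omega$. The function $F_1$ is the GUE Tracy--Widom distribution \cite{TW}, and the $F_k$ are its higher order analogues \cite{LMS,CCG}. As $0<F_k(0)<1$, the regular expansion is false at a double point, although each of its terms stays finite there. Theorem \ref{T} also gives the crossover from (\ref{main}) to the regular regime. The theorem of \cite{BHWY} is an input to the proof. Cusps and disconnected droplets are not treated.

Section 2 specifies the plasma and a deformation which opens its necks. In Section 3 the ratio of the original and deformed partition functions is reduced to a Gram determinant of edge states. This determinant is evaluated in Section 4, which gives the main theorem. Section 5 makes the result explicit for packings of spherical caps.

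\section{The plasma system}

We work in the plane, onto which the sphere is projected stereographically, and write $dA=d^2z/\pi$ and $\Delta=\partial\db$. The partition function is
$$
Z_N[Q]=\frac1{N!}\int_{\C^N}\prod_{k<l}|z_k-z_l|^2\prod_{l=1}^Ne^{-NQ(z_l)}\,dA(z_l).
$$
Here $Q:\C\to(-\infty,\infty]$ is lower semicontinuous and $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Throughout, we assume that there is a connected compact set $S$ with the following properties.
\begin{itemize}
\item[(H1)] Near $S$, $Q$ is real-analytic and $\Delta Q>0$. The measure $d\mu=\Delta Q\,1_S\,dA$ has mass one and support $S$.
\item[(H2)] For a suitable constant, $\check Q(z)=\int\log|z-w|^2d\mu(w)+{\rm const}$ equals $Q$ on $S$ and is smaller than $Q$ elsewhere.
\item[(H3)] The complement of $S$ in the Riemann sphere has finitely many components $\Omega_0\ni\infty,\Omega_1,\dots,\Omega_{p-1}$, called holes. The conformal maps $\psi_j$ from the unit disk onto $\Omega_j$ continue analytically across the unit circle, with $\psi_j'\ne0$ there.
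\end{itemize}
Thus $S$ is the droplet and $\chi=2-p$. In view of \cite{Sa}, the role of (H3) is to exclude cusps. We put $w_j=\psi_j(0)$ and choose $w_0=\infty$.

A double point is a point $\omega=\psi_i(a)=\psi_j(b)$ with $|a|=|b|=1$ and $(i,a)\ne(j,b)$. We allow $i=j$. The two boundary arcs through $\omega$ border disjoint open sets, so they are tangent and there is no third arc. They do not coincide, since $S$ is the support of $\mu$. Hence double points are finite in number. After a rigid motion taking $\omega$ to $0$, the droplet is locally the region between two graphs, that of $a$ lying above that of $b$, whose vertical distance is
$$
\kappa_\omega x^{2k_\omega}(1+O(x)),\qquad \kappa_\omega>0 .
$$
Let $k_j$ be the largest $k_\omega$ on $\partial\Omega_j$, with $k_j=1$ if there is none, and let $k_*=\max k_j$.

To open the necks we add charge from inside each hole. Fix a compact set $W$ which has $S$ in its interior and contains no $w_j$. For real $\lambda>0$ and $m=(m_0,\dots,m_{p-1})\in\mathbb R^p$ such that $N=\lambda+\sum_jm_j$ is a positive integer, set
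\begin{equation}\label{Zm}
Z_\lambda(m)=\frac1{N!}\int_{W^N}\prod_{k<l}|z_k-z_l|^2\prod_{l=1}^N|\Lambda_m(z_l)|^2e^{-\lambda Q(z_l)}dA(z_l),
\end{equation}
where $\Lambda_m(z)=\prod_{j\ge1}(z-w_j)^{-m_j}$. By Andr\'eief's identity, (\ref{Zm}) is the Gram determinant of the functions $\Lambda_mz^l$, $0\le l<N$, for
$$
\langle f,g\rangle=\int_Wf\bar g\,e^{-\lambda Q}dA .
$$
Call their span $\mathcal V(m)$. These functions may be multivalued. However, all functions that we pair will be $\Lambda_m$ times a single-valued function, so that $f\bar g$ and $f/g$ are single-valued.

The holes respond to the added charge by Laplacian growth. To keep touching arcs apart, we describe this on separate disks $\Sigma_j=\{|\xi|<1+\eta\}$, called sheets, which $\psi_j$ immerses in the sphere. We take $\eta$ so small that the ring $||\xi|-1|\le\eta$ is mapped into $W$ and into the neighbourhood in (H1). On $\Sigma_j$ put $q=Q\circ\psi_j$. The function $\check Q\circ\psi_j$ is harmonic for $0<|\xi|<1$ and has analytic boundary values. Let $h_0$ be its harmonic continuation to $\Sigma_j\setminus\{0\}$. The index $j$ is often omitted, and $c,C$ denote positive constants.

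\begin{proposition}\label{Pflow}
If $\eta$ and then $\delta$ are small enough, there are conformal maps $\varphi_\tau$ on $\Sigma_j$, analytic in $\tau\in[-4\delta,4\delta]$, with $\varphi_0(\xi)=\xi$, $\varphi_\tau(0)=0$ and the following properties. The curve $\Gamma_\tau=\{|\varphi_\tau|=1\}$ moves inwards with positive speed as $\tau$ increases. With
\begin{equation}\label{h}
h_\tau=h_0-\int_0^\tau\log|\varphi_t|^2\,dt,
\end{equation}
we have $q-h_\tau=V_\tau^2$ in a fixed ring about the unit circle, where $V_\tau$ is real-analytic in $(\tau,\xi)$, vanishes simply on $\Gamma_\tau$, and is positive inside it. Moreover
\begin{equation}\label{gauss}
q-h_\tau\ge c\,{\rm dist}(\xi,\Gamma_\tau)^2\qquad\text{on }\Sigma_j\cap\psi_j^{-1}(W).
\end{equation}
\end{proposition}

\proof By (H3), $\Delta q$ is positive and real-analytic near the unit circle. Consider the weighted Hele-Shaw equation
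$$
\partial_\tau\gamma_\tau(\zeta)=-\zeta\gamma_\tau'(\zeta)P_\tau(\zeta),\qquad
{\rm Re}\,P_\tau=\frac1{2\,\Delta q(\gamma_\tau)\,|\gamma_\tau'|^2}\quad\text{on }|\zeta|=1,
$$
with $P_\tau$ holomorphic in the disk, $P_\tau(0)$ real and $\gamma_0(\zeta)=\zeta$. For small $\tau$ of either sign it has a solution which is analytic in $\tau$ and holomorphic in a disk of radius greater than one. This is the local existence theorem for analytic data, a consequence of the abstract Cauchy--Kovalevskaya theorem \cite{HS}. Put $\varphi_\tau=\gamma_\tau^{-1}$.

Let $\tau(\xi)$ be the time at which $\Gamma_\tau$ passes through $\xi$, and set $\tilde q(\xi)=h_{\tau(\xi)}(\xi)$. Since $\partial_\tau h_\tau=0$ on $\Gamma_\tau$, we have $\partial\tilde q=\partial h_\tau$ there, and so $\Delta\tilde q=-\db\tau\cdot\varphi_\tau'/\varphi_\tau$. On $\Gamma_\tau$ the equation gives $\partial_\tau\log|\varphi_\tau|^2=|\varphi_\tau'|^2/\Delta q$. Differentiating $\log|\varphi_{\tau(\xi)}(\xi)|^2=0$ therefore yields $\Delta\tilde q=\Delta q$.

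By (H2), and because $\check Q$ is $C^1$, the functions $q$ and $\tilde q$ have the same Cauchy data on the unit circle. Hence they are equal. Thus $q-h_\tau$ vanishes with its gradient on $\Gamma_\tau$ and has positive Laplacian. This gives $V_\tau$, and (\ref{gauss}) near the circle. Elsewhere (\ref{gauss}) follows for small $\delta$ from (H2) and compactness. \qed

For $t\in[0,4\delta]^p$, shrink the $j$th hole to the image of the inside of $\Gamma_{t_j}$, and call the resulting droplet $S_t$. Let $Y_t$ equal $Q$ on $S_t$ and $h_{t_j}\circ\psi_j^{-1}$ in the $j$th hole. Then $Y_t<Q$ on $W\setminus S_t$. With $|t|=\sum t_j$, define
\begin{equation}\label{Qt}
Q_t=\frac{Q+\sum_{j\ge1}t_j\log|z-w_j|^2}{1+|t|},\qquad
\check Q_t=\frac{Y_t+\sum_{j\ge1}t_j\log|z-w_j|^2}{1+|t|}.
\end{equation}
By Proposition \ref{Pflow}, $\check Q_t$ is $C^1$ on $\C$, has Laplacian $\Delta Q_t\,1_{S_t}$, and is $\log|z|^2+O(1)$ at infinity. So $S_t$ is the droplet of $Q_t$ on $W$, and the weight in (\ref{Zm}) is $e^{-NQ_t}$ when $m=\lambda t$. If all $t_j>0$, then $S_t$ is a connected neighbourhood of $S$ bounded by disjoint analytic Jordan curves.

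The choice of $W$ has little effect.

\begin{proposition}\label{Ploc}
Let $|m_j|\le4\delta\lambda$ and $t_j=\max(m_j,0)/\lambda$. Suppose that $W'\subset W''$ both contain a fixed neighbourhood of $S_t$. Enlarging the domain in (\ref{Zm}) from $W'$ to $W''$ increases $\log Z_\lambda(m)$ by at most
$$
C\lambda^2\int_{W''\setminus W'}e^{-\lambda(Q-Y_t)}dA .
$$
This remains true if $Q$ is altered outside that neighbourhood.
\end{proposition}

\proof Let $f\in\mathcal V(m)$ have norm one over $W'$. The submean inequality on disks of radius $\lambda^{-1/2}$ gives $|f|^2\le C\lambda e^{\lambda Q}$ on $S_t$. In the $j$th hole $\log|f|^2-\lambda Y_t$ is subharmonic and bounded above near $w_j$. Hence $|f|^2\le C\lambda e^{\lambda Y_t}$ everywhere. Apply this to an orthonormal basis, and use $\log\det(I+B)\le\tr B$ for $B\ge0$. \qed

In particular $\log Z_N[Q]=\log Z_N(0)+O(e^{-cN})$.

\section{Edge states and a Gram determinant}

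We compare two parameter vectors $m$ and $m'$ such that $L_j=m_j'-m_j$ is an integer and
\begin{equation}\label{range}
-C_1\lambda^{1/(2k_j+1)}\le m_j\le\delta\lambda,\qquad 2\delta\lambda\le m_j'\le3\delta\lambda .
\end{equation}
Here $C_1$ is an arbitrary fixed constant, and all estimates are uniform in this range as $\lambda\to\infty$. The space $\mathcal V(m)$ is cut out of $\mathcal V(m')$ by $L_j$ linear conditions at each $w_j$. We shall write these conditions as functionals which are almost orthonormal, except for overlaps at the double points.

The states representing these functionals are versions of the quasipolynomials of Hedenmalm and Wennman \cite{HW}. We construct them with the error function ansatz of Hedenmalm \cite{He}. In the next proposition $j$ and $\tau$ are fixed, and $V=V_\tau$ is regarded as a function of $\zeta=\varphi_\tau(\xi)$.

\begin{proposition}\label{Pedge}
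Let $X_0$ be holomorphic and zero-free in the closed unit disk, with $X_0(0)>0$ and $|X_0|^2=|\nabla V|/2$ on $|\zeta|=1$. There are functions $X=X_0+O(1/\lambda)$ and $U=1/X_0+O(1/\lambda)$, holomorphic in a fixed larger disk and with $|X(0)U(0)|=1$, such that
\begin{align}\label{repr}
\frac1{2\pi i}\oint_{|\zeta|=1}gU\frac{d\zeta}\zeta
={}&\sqrt{\frac\lambda\pi}\int g\bar Xe^{-\lambda V^2}dA\nonumber\\
&+O\Big(\int\big(\lambda^{-3/2}|g|+|\db g|\big)e^{-\lambda V^2}dA\Big)
\end{align}
for every smooth $g$ supported in a fixed thin ring about $|\zeta|=1$. Up to $O(\lambda^{-2})$, $\log|U(0)|$ is affine in $1/\lambda$, with coefficients analytic in $\tau$.
\end{proposition}

\proof For $l=0,1$ we find $X_l,U_l$ holomorphic in the closed disk, and $B_l$ real-analytic near the circle, such that
\begin{equation}\label{rec}
\bar X_l+\zeta^{-1}U_l\,\db V-\db B_{l-1}=-2B_lV\db V,\qquad B_{-1}=0 .
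\end{equation}
It is enough to make the left side vanish on the circle, since division then defines $B_l$. On the circle $-\zeta^{-1}\db V=|X_0|^2$, so for $l=0$ we take $U_0=1/X_0$. For $l=1$ the condition reads
$$
\overline{X_1/X_0}-X_0U_1=\db B_0/\bar X_0 .
$$
It is solved by splitting the Fourier series of the right side into negative and non-negative frequencies. All these functions depend analytically on $\tau$.

Put $X=X_0+X_1/\lambda$, define $U$ and $B$ likewise, and set
$$
u=\frac U\zeta\Big(\sqrt{\frac\lambda\pi}\int_V^\infty e^{-\lambda v^2}dv-1_{|\zeta|>1}\Big)+\frac{Be^{-\lambda V^2}}{\sqrt{\pi\lambda}} .
$$
Then $|u|\le Ce^{-\lambda V^2}$, and on the circle the inner boundary value of $u$ exceeds the outer one by $U/\zeta$. Off the circle, (\ref{rec}) gives
$$
\db u=\sqrt{\lambda/\pi}\,\big(\bar X+\lambda^{-2}\db B_1\big)e^{-\lambda V^2}.
$$
Stokes' theorem for $gu$ on each side of the circle proves (\ref{repr}). Finally, divide both $X$ and $U$ by $|X(0)U(0)|^{1/2}=1+O(1/\lambda)$. \qed

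Our indices are pairs $\alpha=(j,r)$ with $1\le r\le L_j$. To $\alpha$ we attach the time
$$
\tau_{j,r}=(m_j+r+\iota_j)/\lambda,\qquad \iota_0=1,\quad\iota_j=0\ \ (j\ge1),
$$
together with the corresponding coordinate $\zeta$ and functions $X_\alpha,U_\alpha$. At this time $\lambda h_\tau-\log|\Lambda_m\circ\psi_j|^2$ is harmonic on $\Sigma_j$, apart from an integer multiple of $\log|\xi|^2$. So there is a function $E_\alpha$, equal to $\Lambda_m\circ\psi_j$ times a meromorphic function on $\Sigma_j$, with $|E_\alpha|^2=e^{\lambda h_\tau}$. The same holds for $r=0$. By (\ref{h}) we may choose the phases so that
\begin{equation}\label{E}
E_{j,r}=E_{j,0}\,\xi^{-r}\exp\Big(-\lambda\int_{\tau_{j,0}}^{\tau_{j,r}}\log\frac{\varphi_t(\xi)}\xi\,dt\Big).
\end{equation}

For $f\in\mathcal V(m')$, define $g$ on $\Sigma_j$ by $f\,dz=gE_\alpha\,d\zeta$. Near the circle we then have $|f|^2e^{-\lambda Q}dA(z)=|g|^2e^{-\lambda V^2}dA(\zeta)$. Put
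$$
\ell_\alpha(f)=\Big(\frac\pi\lambda\Big)^{1/4}\frac1{2\pi i}\oint_{|\zeta|=1}gU_\alpha\frac{d\zeta}\zeta .
$$
If the growth of $f$ at $w_j$ exceeds that allowed in $\mathcal V(m)$ by $r'$ orders, then $g$ has order $r-r'$ at $\zeta=0$. (The shift $\iota_0$ makes this true at infinity.) In particular every $\ell_\alpha$ vanishes on $\mathcal V(m)$. Write $\ell_\alpha=\langle\cdot,\hat e_\alpha\rangle$ with $\hat e_\alpha\in\mathcal V(m')$, and let $\mathcal G_{\alpha\alpha'}=\langle\hat e_{\alpha'},\hat e_\alpha\rangle$.

By an \emph{expansion} we shall mean a linear combination of $\lambda^2$, $\lambda\log\lambda$, $\lambda$, $\log\lambda$ and $1$ whose coefficients are functions of $t$.

\begin{proposition}\label{Pgram}
There is an expansion $\Psi_\lambda(t)$, with coefficients real-analytic on $[-3\delta,3\delta]^p$, such that
\begin{equation}\label{ratio}
\log Z_\lambda(m)-\Psi_\lambda(m/\lambda)=\log Z_\lambda(m')-\Psi_\lambda(m'/\lambda)+\log\det\mathcal G+O(1/\lambda).
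\end{equation}
\end{proposition}

\proof Complete the basis $\Lambda_mz^l$ of $\mathcal V(m)$ to a basis of $\mathcal V(m')$ by adjoining
$$
f_{0,r}=\Lambda_mz^{N-1+r},\qquad f_{j,r}=\Lambda_m(z-w_j)^{-r}\quad(j\ge1).
$$
By the confluent Vandermonde formula, the change from the basis $\Lambda_{m'}z^l$ has a determinant of modulus $\prod_{1\le i<j}|w_i-w_j|^{L_iL_j}$. The matrix $\ell_\alpha(f_{\alpha'})$ is block diagonal in $j$ and triangular in $r$. Its diagonal entries are residues, and they satisfy
$$
|\ell_\alpha(f_\alpha)|^2=H_j(\tau_\alpha)\prod_{i\ge1,\,i\ne j}|w_i-w_j|^{-2m_i},
$$
the product being absent for $j=0$. Here
$$
H_j(\tau)=\sqrt{\pi/\lambda}\;|U(0)|^2R_j(\tau)^2e^{-\lambda A_j(\tau)} .
$$
In the local coordinate $z-w_j$ (or $1/z$ if $j=0$), $A_j(\tau)$ is the constant term of $h_\tau$ at $w_j$, and $R_j(\tau)$ is the modulus of the derivative of that coordinate with respect to $\zeta$ at $0$. Both are analytic in $\tau$.

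It follows that the $\hat e_\alpha$ form a basis of $\mathcal V(m')\ominus\mathcal V(m)$. The projections of the $f_\alpha$ onto this space have Gram determinant $|\det\ell_\alpha(f_{\alpha'})|^2/\det\mathcal G$. Since $m_iL_j+m_jL_i+L_iL_j=m_i'm_j'-m_im_j$, we obtain the exact identity
$$
Z_\lambda(m')\det\mathcal G=Z_\lambda(m)\prod_\alpha H_j(\tau_\alpha)\prod_{1\le i<j}|w_i-w_j|^{-2(m_i'm_j'-m_im_j)} .
$$
By Proposition \ref{Pedge}, $\log H_j(\tau)+\frac12\log\lambda$ is, up to $O(\lambda^{-2})$, a combination of $\lambda$, $1$ and $1/\lambda$ with analytic coefficients. Euler--Maclaurin summation over $r$ now gives (\ref{ratio}). \qed

We next approximate $\hat e_\alpha$. On $\Sigma_j$ define the edge state
$$
e_\alpha=(\lambda/\pi)^{1/4}X_\alpha E_\alpha\,\frac{d\zeta}{dz}.
$$
By (\ref{gauss}) it has norm $O(1)$ over $W$, and it is exponentially small in norm outside any fixed neighbourhood of $\Gamma_{\tau_\alpha}$.

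About each double point $\omega=\psi_i(a)=\psi_j(b)$ fix a small disk, and a smooth cutoff $\Upsilon_\omega$ supported in it and equal to $1$ near $\omega$. In this disk a superscript $a$ or $b$ indicates composition with the corresponding local inverse of $\psi_i$ or $\psi_j$. For $\alpha=(i,r)$ and $\alpha'=(j,r')$ put
\begin{equation}\label{J}
J^\omega_{\alpha\alpha'}=\int\Upsilon_\omega\,e^b_{\alpha'}\,\overline{e^a_\alpha}\;e^{-\lambda Q}dA ,
\end{equation}
and let all other entries of $J^\omega$ be zero.

\begin{proposition}\label{Pentries}
Entrywise, $\mathcal G=I+\sum_\omega\big(J^\omega+(J^\omega)^\dagger\big)+O(\lambda^{-2})$.
\end{proposition}

\proof Let $t'=m'/\lambda$ and $N'=\lambda+\sum m_j'$. Choose $\eta'<\eta$, independent of $\lambda$, with two properties. First, each $\psi_j$ maps $1\le|\xi|\le1+\eta'$ into $S_{t'}$. This is possible because $t'_j\ge2\delta$. Second, two distinct points of the disks $|\xi|\le1+\eta'$ have the same image only if they lie near the two preimages of some $\omega$, with image in $\{\Upsilon_\omega=1\}$. This is possible by compactness, since the $\psi_j$ are immersions.

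Let $\Upsilon$ be a smooth cutoff equal to $1$ for $|\xi|\le1+\eta'/2$ and to $0$ for $|\xi|\ge1+\eta'$. Push the edge state down to the plane by
$$
\tilde e_\alpha(z)=\sum_{\psi_j(\xi)=z}\Upsilon(\xi)e_\alpha(\xi).
$$
Since $\tau_\alpha\ge-o(1)$, the set $\{\Upsilon\ne1\}$ stays a fixed distance from $\Gamma_{\tau_\alpha}$. For $f\in\mathcal V(m')$, apply (\ref{repr}) to $g$ times a fixed cutoff equal to $1$ near $|\zeta|=1$. By (\ref{gauss}) the errors due to cutoffs are $O(e^{-c\lambda})\|f\|$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{approx}
\ell_\alpha(f)=\langle f,\tilde e_\alpha\rangle+O(\lambda^{-2})\|f\| .
\end{equation}

We claim that $\tilde e_\alpha$ is exponentially close to $\mathcal V(m')$. The function $v=\tilde e_\alpha/\Lambda_{m'}$ is smooth on $\C$ and is $O(|z|^{N'-1})$ at infinity. H\"ormander's theorem \cite[Theorem 4.2.1]{Ho} provides, for any subharmonic $\phi$, a solution of $\db u=\db v$ with
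$$
\int\frac{|u|^2e^{-\phi}}{1+|z|^2}\,dA\le\int|\db v|^2e^{-\phi}(1+|z|^2)\,dA .
$$
Take $\phi=N'\check Q_{t'}$. The support of $\db v$ lies in $S_{t'}$, where $\check Q_{t'}=Q_{t'}$, so the right side is $O(e^{-c\lambda})$. Finiteness of the left side forces the entire function $v-u$ to be a polynomial of degree less than $N'$. As $\check Q_{t'}\le Q_{t'}$ on $W$, we also have $\|\Lambda_{m'}u\|=O(e^{-c\lambda})$. This proves the claim. Together with (\ref{approx}) it gives $\|\hat e_\alpha-\tilde e_\alpha\|=O(\lambda^{-2})$.

It remains to expand $\langle\tilde e_{\alpha'},\tilde e_\alpha\rangle$ as a sum over pairs of preimages. Distinct preimages contribute the matrices $J^\omega$ and their adjoints, up to $O(e^{-c\lambda})$. Equal preimages occur only for $\alpha=(j,r)$ and $\alpha'=(j,r')$, and by Hermitian symmetry we may take $r'\le r$. The function $g$ defined by $e_{\alpha'}dz=gE_\alpha d\zeta$ is then holomorphic on $\Sigma_j$, and it vanishes at $0$ if $r'<r$. So by (\ref{repr}) this contribution is $O(\lambda^{-2})$ if $r'<r$, and $X_\alpha(0)U_\alpha(0)+O(\lambda^{-2})$ if $r'=r$. In the latter case it is positive, and hence equals $1+O(\lambda^{-2})$. \qed

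\section{Free energy}

\subsection{The contribution of a double point}

For $k\ge1$, let $\mathcal C$ consist of the two rays from $i$ with directions $\theta$ and $\pi-\theta$, where $\theta=\pi/(8k+4)$, traversed from left to right. Define
$$
\Ai_k(x)=\frac1{2\pi}\int_{\mathcal C}\exp\Big(\frac{iu^{2k+1}}{2k+1}+ixu\Big)du,\qquad
F_k(s)=\det(I-\mathsf A_s^2),
$$
where $\mathsf A_s$ acts on $L^2(0,\infty)$ with kernel $\Ai_k(s+x+y)$. Thus $\Ai_1$ is the Airy function and $F_1$ is the GUE Tracy--Widom distribution.

The function $\Ai_k$ is entire and real on the real axis. Because ${\rm Im}\,u\ge1$ on $\mathcal C$, both $\Ai_k$ and $\Ai_k'$ are $O(e^{-x})$ on each half-line $[-C,\infty)$. So $F_k$ is Lipschitz there and tends to $1$ at $+\infty$.

Furthermore $0<F_k(s)<1$. Indeed, $\Ai_k$ is the Fourier transform of a unimodular function, so the same kernel defines a unitary operator on $L^2(\mathbb R)$, of which $\mathsf A_s$ is a non-zero compact compression. If $\|\mathsf A_s\|$ were $1$, some non-zero $f\in L^2(0,\infty)$ would have an image vanishing on the negative axis. This is impossible, since that image is entire.

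To a double point $\omega=\psi_i(a)=\psi_j(b)$ we attach the numbers $v_a=1/|\psi_i'(a)|$, $v_b=1/|\psi_j'(b)|$ and
\begin{equation}\label{s}
\eps_\omega=\big(2\kappa_\omega\,\Delta Q(\omega)\,\lambda\big)^{-1/(2k_\omega+1)},\qquad
s_\omega=\eps_\omega(v_am_i+v_bm_j).
\end{equation}
In the range (\ref{range}), $s_\omega$ is bounded below.

\begin{proposition}\label{Pairy}
Write $k,\eps,s$ for $k_\omega,\eps_\omega,s_\omega$. There is a unimodular number $\vartheta$, independent of $r$ and $r'$, such that
\begin{align}\label{airy}
J^\omega_{(i,r),(j,r')}={}&\vartheta\,a^r\bar b^{r'}\,\eps\sqrt{v_av_b}\,\Ai_k\big(s+\eps v_ar+\eps v_br'\big)\nonumber\\
&+O\big(\eps^2e^{-c\eps(r+r')}+\lambda^{-2}\big).
\end{align}
\end{proposition}

\proof Use the coordinates of Section 2, so that $\omega=0$, and let $\tau,\tau'$ be the times of $\alpha=(i,r)$ and $\alpha'=(j,r')$. Write $V^a=V^a_\tau$ and $V^b=V^b_{\tau'}$. Their zero sets are graphs, which move apart with positive speed as $\tau$ and $\tau'$ increase. Since $\tau,\tau'\ge-C\lambda^{-2/3}$, on the support of $\Upsilon_\omega$ we have
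\begin{equation}\label{apart}
|V^a|+|V^b|\ge c\big(|z|^{2k}+|\tau|+|\tau'|\big)-C\lambda^{-2/3}.
\end{equation}
The integrand of (\ref{J}) is $O(\lambda^{1/2}e^{-\lambda((V^a)^2+(V^b)^2)/2})$. Hence if $|\tau|+|\tau'|\ge\lambda^{-2/5}$, both (\ref{J}) and the main term of (\ref{airy}) are $O(e^{-c\lambda^{1/5}})$. We may therefore assume that $|\tau|+|\tau'|<\lambda^{-2/5}$.

Apply (\ref{repr}) on the sheet of $a$, with $g$ corresponding to $\Upsilon_\omega e^b_{\alpha'}$. By (\ref{apart}) the term involving $\db g$ is exponentially small. This leaves a contour integral,
\begin{equation}\label{contour}
J^\omega_{\alpha\alpha'}=\frac1{2\pi i}\int_{V^a=0}\Upsilon_\omega\,\frac{E^b_{\alpha'}}{E^a_\alpha}\,X^b_{\alpha'}U^a_\alpha\,\frac{(\varphi^b_{\tau'})'}{\varphi^a_\tau}\,dz+O(\lambda^{-2}).
\end{equation}
By (\ref{E}), the ratio $E^b_{\alpha'}/E^a_\alpha$ equals $a^r\bar b^{r'}e^{\lambda\Theta}$ times a unimodular constant independent of $r,r'$, where
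$$
\Theta=\Theta_0+\int_0^\tau\log\frac{\varphi_t^a}a\,dt-\int_0^{\tau'}\log\frac{\varphi^b_t}b\,dt .
$$
Here $\Theta_0$ is holomorphic, $\Theta_0(0)=0$ and $2\,{\rm Re}\,\Theta_0=h_0^b-h_0^a$.

Let $\mathcal S_a,\mathcal S_b$ be the Schwarz functions of the two arcs of $\partial S$, that is, the holomorphic functions equal to $\bar z$ on them. Reflecting a point of the upper arc in the lower one shows that $\mathcal S_b-\mathcal S_a=2i\kappa_\omega z^{2k}(1+O(z))$. Regarding $\partial Q$ as a power series in $(z,\bar z)$, we have $\partial h_0^a=\partial Q(z,\mathcal S_a(z))$, and likewise for $b$. Consequently
\begin{equation}\label{Th0}
\Theta_0'(z)=2i\kappa_\omega\Delta Q(\omega)\,z^{2k}(1+O(z)).
\end{equation}
Since the hole of $a$ lies above and that of $b$ below,
$$
\log(\varphi^a_t/a)=iv_az+O(|z|^2+|t|),\qquad \log(\varphi^b_t/b)=-iv_bz+O(|z|^2+|t|).
$$
Put $z=\eps u$, $x=\eps\lambda(v_a\tau+v_b\tau')$ and $\Xi=1+\eps\lambda(|\tau|+|\tau'|)$. Then
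\begin{equation}\label{phase}
\lambda\Theta=\frac{iu^{2k+1}}{2k+1}+ixu+O\big(\eps|u|^{2k+2}+\eps\,\Xi|u|^2+\lambda(\tau^2+\tau'^2)\big).
\end{equation}
By (\ref{range}), $x\ge c\,\Xi-C$ and $\Xi\ge c\eps(r+r')$. Since $\eps\ge c\lambda^{-1/3}$, the last error term in (\ref{phase}) is both $O(\eps\,\Xi^2)$ and $o(\Xi)$.

Fix a small radius $r_0$. On the contour in (\ref{contour}) we have $2\,{\rm Re}\,\Theta=-(V^b)^2$, so by (\ref{apart}) the part with $|z|\ge r_0$ contributes $O(e^{-c\lambda})$. Deform the rest to $\eps\,\mathcal C\cap\{|z|\le r_0\}$, together with two arcs of $|z|=r_0$. By (\ref{Th0}), ${\rm Re}\,\Theta_0$ decreases along these arcs away from the original contour. As $\Theta-\Theta_0=o(1)$, the arcs also contribute $O(e^{-c\lambda})$.

On $\mathcal C$ the main term of (\ref{phase}) has real part at most $C-c(|u|^{2k+1}+\Xi|u|)$. If $r_0$ is small, the error term absorbs at most half of this decay. The error term is also bounded by $\eps$ times a polynomial in $|u|$ and $\Xi$.

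At $z=0$ and time zero, $|X_0^a|^2=\sqrt{\Delta Q(\omega)/2}\,/v_a$, and likewise for $b$. So the factor $X^b_{\alpha'}U^a_\alpha(\varphi^b_{\tau'})'/\varphi^a_\tau$ is a constant of modulus $\sqrt{v_av_b}$, plus $O(\eps|u|+\eps\,\Xi)$. Integration over $u$ gives
$$
J^\omega_{\alpha\alpha'}=\vartheta\,a^r\bar b^{r'}\eps\sqrt{v_av_b}\,\Ai_k(x)+O(\eps^2e^{-c\,\Xi}+\lambda^{-2}).
$$
Since $x=s+\eps v_ar+\eps v_br'+O(\eps)$, this is (\ref{airy}). \qed

Each double point thus contributes a discretized Hankel operator, much as in the Borodin--Okounkov formula for Toeplitz determinants \cite{BO}. The phases $a^r$ decouple different double points, and also the two sides of a self-contact.

\begin{proposition}\label{Pdet}
With $\eps_*=\lambda^{-1/(2k_*+1)}$, we have
$$
\log\det\mathcal G=\sum_\omega\log F_{k_\omega}(s_\omega)+O(\eps_*).
$$
\end{proposition}

\proof Let $\|B\|_*=\|B\|_2+|\tr B|$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The function $\det(I+B)=\det_2(I+B)e^{\tr B}$ is Lipschitz on $\|\cdot\|_*$-bounded sets, uniformly in the dimension \cite[Theorem 9.2]{Si}. Call $B$ negligible if $\|B\|_*=O(\eps_*)$. The product of a negligible matrix with one of bounded Hilbert--Schmidt norm is negligible.

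Regard the preimages $a,b$ of a double point as points of the disjoint union of the $p$ circles. Let $T^a$ be the matrix formed by the main term of (\ref{airy}), and let $T^b=(T^a)^\dagger$. These have bounded Hilbert--Schmidt norm. The dimension is $O(\lambda)$, so by Propositions \ref{Pentries} and \ref{Pairy} the matrix $\mathcal G-I-\sum_\omega(T^a+T^b)$ is negligible.

Let $a'\ne b$ be a preimage of a double point $\omega'$, possibly with $a'=a$. We claim that $T^aT^{a'}$ is negligible. It vanishes if $a'$ and $b$ lie on different circles. Otherwise its $(r,r'')$ entry is a sum over $r'$ of $(\bar ba')^{r'}$ times a sequence whose supremum and total variation are
$$
O\big(\eps_\omega\eps_{\omega'}\,e^{-c\eps_\omega r-c\eps_{\omega'}r''}\big).
$$
As $\bar ba'\ne1$, summation by parts bounds the entry by the same quantity, and the claim follows. In the same way $\tr T^a=O(\eps_*)$.

Hence $\mathcal G$ differs negligibly from $\prod_\omega(I+T^a+T^b)$. For each $\omega$, the difference
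$$
(I-T^b)(I+T^a+T^b)(I-T^a)-(I-T^bT^a)
$$
is negligible, since each of its terms contains $(T^a)^2$ or $(T^b)^2$. So is $(I-T^a)e^{T^a}-I$, which shows that $\det(I-T^a)=1+O(\eps_*)$, and likewise for $b$. Therefore
$$
\det\mathcal G=\prod_\omega\det\big(I-(T^a)^\dagger T^a\big)+O(\eps_*).
$$
The phases cancel in each factor. With the phases removed, $T^a$ is the matrix of an integral operator whose kernel is constant on rectangles of sides $\eps_\omega v_a$ and $\eps_\omega v_b$. This operator differs from $\mathsf A_{s_\omega}$ by $O(\eps_\omega)$ in Hilbert--Schmidt norm. So the factor is $F_{k_\omega}(s_\omega)+O(\eps_*)$. These numbers are bounded away from zero, and we may take logarithms. \qed

\subsection{The large $N$ expansion}

We recall the regular case. Put $\sigma=\frac12\log\Delta Q$, and let $\sigma^H$ be its bounded harmonic extension from $\partial S$ into the holes. Let $\partial_n$ be the normal derivative pointing out of $S$, taken from the side of the hole in the case of $\sigma^H$. Let $K$ be the signed curvature of $\partial S$, with $\int_{\partial S}K\,ds=2\pi\chi$. With $\psi_\infty(w)=\psi_0(1/w)$, set
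\begin{align*}
I_Q&=\iint\log\frac1{|z-w|}\,d\mu(z)d\mu(w)+\int Q\,d\mu,\\
\mathcal L&=\sum_{j\ge1}\Big(\int_{|w|<1}\Big|\frac{\psi_j''}{\psi_j'}\Big|^2dA+4\log|\psi_j'(0)|\Big)+\int_{|w|>1}\Big|\frac{\psi_\infty''}{\psi_\infty'}\Big|^2dA-4\log|\psi_\infty'(\infty)|.
\end{align*}
With $\zeta'(-1)$ referring to the Riemann zeta function, define
\begin{align}\label{EN}
\mathcal E_N[Q]={}&-I_QN^2-\frac N2\log\frac N{2\pi}-N\int\sigma\,d\mu-\frac\chi{12}\log N+\chi\,\zeta'(-1)+\frac{\mathcal L}{24}\nonumber\\
&+\frac13\int_S|\partial\sigma|^2dA-\frac1\pi\int_{\partial S}\Big(\frac{\sigma K}{12}+\frac{\sigma\,\partial_n\sigma^H}8+\frac{\partial_n\sigma}{16}\Big)ds .
\end{align}
The boundary integrals are taken along the $p$ curves $\psi_j(e^{i\theta})$, so (\ref{EN}) is meaningful under (H3). After division by $N!$, Theorem 1.1 of \cite{BHWY} states the following.

\medskip\noindent
{\it If, in addition to our hypotheses, $Q$ is finite and $C^2$ on $\C$ and $\partial S$ consists of disjoint regular analytic Jordan curves, then $\log Z_N[Q]=\mathcal E_N[Q]+O(1/N)$.}
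\medskip

For $t\in[0,3\delta]^p$, let $\mathcal E_\lambda(t)$ be (\ref{EN}) for the potential $Q_t$, the droplet $S_t$ and $N=\lambda(1+|t|)$. It is an expansion in the sense of Section 3. Its coefficients are continuous on the closed cube, since the maps $\psi_j\circ\varphi_{t_j}^{-1}$ and their derivatives depend continuously on $t$ up to the circle.

\begin{theorem}\label{T}
Let $Q$ have a connected droplet satisfying (H1)--(H3). Then the coefficients of $\mathcal E_\lambda(t)$ extend real-analytically from $[0,\delta]^p$ to $[-\delta,\delta]^p$. For every $C_1>0$, uniformly for $-C_1\lambda^{1/(2k_j+1)}\le m_j\le\delta\lambda$,
\begin{equation}\label{cross}
\log Z_\lambda(m)=\mathcal E_\lambda(m/\lambda)+\sum_\omega\log F_{k_\omega}(s_\omega)+O\big(\lambda^{-1/(2k_*+1)}\big),
\end{equation}
where $s_\omega$ is given by (\ref{s}). In particular (\ref{main}) holds.
\end{theorem}

\proof Fix $t\in(0,3\delta]^p$. Let $\Upsilon$ be a smooth cutoff equal to $1$ near $S_t$, supported in $W$ and in the region where $Q$ is analytic. The potential
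$$
\check Q_t+\Upsilon\,(Q_t-\check Q_t)+(1-\Upsilon)(1+|z|^2)
$$
agrees with $Q_t$ near $S_t$, has droplet $S_t$, and satisfies the hypotheses of the theorem just quoted. By Proposition \ref{Ploc},
\begin{equation}\label{reg}
\log Z_\lambda(\lambda t)=\mathcal E_\lambda(t)+O(1/\lambda)
\end{equation}
as $N=\lambda(1+|t|)\to\infty$ through the integers, with a constant that may depend on $t$.

Take rational points $t\in(0,\delta]^p$ and $t'\in[2\delta,3\delta]^p$, and let $\lambda$ run through the multiples of their common denominator. For $m=\lambda t$ every $s_\omega$ tends to $+\infty$, so $\det\mathcal G\to1$ by Proposition \ref{Pdet}. Then (\ref{ratio}) and (\ref{reg}) show that $\mathcal E_\lambda-\Psi_\lambda$ has the same five coefficients at $t$ as at $t'$. By continuity,
\begin{equation}\label{const}
\mathcal E_\lambda(t)-\Psi_\lambda(t)\quad\text{is independent of }t\in[0,\delta]^p\cup[2\delta,3\delta]^p .
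\end{equation}
Since $\Psi_\lambda$ has analytic coefficients, this provides the analytic extension, and (\ref{const}) then holds on $[-\delta,\delta]^p$ too.

For general $\lambda$ and $m$ the point $m'/\lambda$ cannot be kept fixed, so we need some uniformity in (\ref{reg}). For each integer $N$, with $\lambda=N/(1+|t|)$, the function $N|\log Z_\lambda(\lambda t)-\mathcal E_\lambda(t)|$ is continuous in $t\in[2\delta,3\delta]^p$. By (\ref{reg}) this family of functions is pointwise bounded. By Baire's theorem it is uniformly bounded on some open subcube.

For large $\lambda$, and any $m$ in the stated range, we can choose $m'\in m+\mathbb Z^p$ with $m'/\lambda$ in that subcube. Substituting (\ref{reg}) at $m'/\lambda$, (\ref{const}) and Proposition \ref{Pdet} into (\ref{ratio}) proves (\ref{cross}). Taking $m=0$ and using Proposition \ref{Ploc} gives (\ref{main}). \qed

We remark that (\ref{cross}) covers negative $s_\omega$, where the analytically continued holes overlap. It does not cover the regime $s_\omega\to-\infty$.

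\section{Packings of spherical caps}

We return to the geometry of \cite{FF}, now with any number of caps. Let $d\nu=(1+|z|^2)^{-2}dA$ be normalized area on the sphere, and let $[z,w]$ be the sine of half the angle between two points. Thus
$$
[z,w]^2=\frac{|z-w|^2}{(1+|z|^2)(1+|w|^2)},\qquad [z,\infty]^2=\frac1{1+|z|^2}.
$$
Fix points $w_0=\infty,w_1,\dots,w_{p-1}$ and numbers $q_j>0$, and put $q_*=1+\sum q_j$. Let $\Omega_j$ be the open cap with centre $w_j$ and $\nu(\Omega_j)=q_j/q_*$. We assume that the open caps are disjoint. Any number of them may be tangent.

Their complement $S$ is the droplet of
$$
Q(z)=q_*\log(1+|z|^2)-\sum_{j\ge1}q_j\log|z-w_j|^2,
$$
as is known from \cite{BDSW}. Indeed, up to a constant, $Q-\check Q$ is the sum over $j$ of
$$
q_*\int_{\Omega_j}\log[z,w]^2d\nu(w)-q_j\log[z,w_j]^2 .
$$
This depends only on $u=[z,w_j]^2$, and by Gauss' law its derivative is $-\max(q_j-q_*u,0)/(u(1-u))$. So it is constant outside $\Omega_j$ and larger inside. Thus (H1)--(H3) hold, and $k_\omega=1$ at each tangency.

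For real charges $c_j$ at the centres, put $M=N+\sum c_j$ and define
\begin{align*}
\mathcal I_N(c)&=\frac1{N!}\prod_{i<j}[w_i,w_j]^{2c_ic_j}\int\prod_{k<l}[z_k,z_l]^2\prod_{l=1}^N\prod_j[z_l,w_j]^{2c_j}\,d\nu(z_l),\\
\mathcal B_N(c)&=\frac{G(M+1)^{2-p}}{\Gamma(M+1)^N}\prod_j\frac{G(M-c_j+1)}{G(c_j+1)},
\end{align*}
where $G$ is the Barnes function. For two antipodal charges, $\mathcal I_N=\mathcal B_N$ is the exact evaluation in \cite[Section 4]{FF}. For integer charges in general, $\mathcal I_N$ is a confluent correlation function of the spherical ensemble, that is, of the eigenvalues of $A^{-1}B$ with $A,B$ independent $M\times M$ Ginibre matrices \cite{Kr}. Rougerie \cite{Ro} uses the corresponding representation in the plane for well separated holes.

\begin{proposition}\label{Psep}
Suppose that the $c_j$ are positive integers, and that the caps with centres $w_j$ and areas $c_j/M$ stay a fixed distance apart. Then $\mathcal I_N(c)/\mathcal B_N(c)\to1$ exponentially fast in $M$.
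\end{proposition}

\proof The spherical ensemble is determinantal. Its kernel is the projection in $L^2(\nu)$ onto the functions $z^r(1+|z|^2)^{-(M-1)/2}$, $0\le r<M$, whose squared norms are $n_r=r!\,(M-1-r)!/M!$. Its $(M-N)$-point correlation function is therefore a Gram determinant of kernel functions.

Divide this function by the product of $[y,y']^2$ over pairs within clusters of sizes $c_j$, and let the $j$th cluster shrink to $w_j$. From the joint density, the limit is $\mathcal I_N(c)/\prod_{r<M}n_r$.

On the other hand, rotate $w_j$ to the origin. The span of the kernel functions of the $j$th cluster tends to that of the first $c_j$ monomials, and their Gram determinant, divided as above, tends to $\prod_{r<c_j}n_r^{-1}$. Hence
$$
\mathcal I_N(c)=\frac{\prod_{r<M}n_r}{\prod_j\prod_{r<c_j}n_r}\,\det\mathcal G_0=\mathcal B_N(c)\det\mathcal G_0,
$$
where $\mathcal G_0$ is the Gram matrix of all the rotated normalized monomials. Its diagonal blocks are identities. In the $r$th state about $w_j$, the variable $[z,w_j]^2$ has the beta distribution with parameters $(r+1,M-r)$. For $r<c_j$ this state is exponentially small outside any fixed neighbourhood of the $j$th cap. So the other blocks are exponentially small. \qed

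\begin{proposition}\label{Pcaps}
Let $c_j=q_jN+O(N^{1/3})$ be real, and define $\theta_j\in(0,\pi)$ by $\sin^2(\theta_j/2)=c_j/M$. Let $\theta_{ij}$ be the angle between $w_i$ and $w_j$. Then
$$
\mathcal I_N(c)=\mathcal B_N(c)\prod_{\{i,j\}}F_1\bigg(\frac{M^{2/3}(\theta_{ij}-\theta_i-\theta_j)}{(2\cot\theta_i+2\cot\theta_j)^{1/3}}\bigg)\big(1+O(N^{-1/3})\big),
$$
where the product runs over the pairs for which $\Omega_i$ and $\Omega_j$ are tangent.
\end{proposition}

\proof Put $\lambda=(M+1)/q_*$ and $m_j=\lambda q_j-c_j-\iota_j$, so that $N=\lambda+\sum m_j$. In the plane, the one-body weight in $\mathcal I_N(c)$ is a constant times $|\Lambda_m|^2e^{-\lambda Q}$. Since $Q-\check Q$ has a logarithmic pole at each $w_j$, the bound of Proposition \ref{Ploc}, with $W'=W$ and $W''=\C$, is exponentially small whenever $t=m/\lambda$ is small. Up to that error, $\log\mathcal I_N(c)=\log Z_\lambda(m)+P(\lambda,m)$ for a fixed quadratic polynomial $P$.

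Stirling's formula and
\begin{equation}\label{barnes}
\log G(x+1)=\frac{x^2}2\log x-\frac{3x^2}4+\frac x2\log2\pi-\frac{\log x}{12}+\zeta'(-1)+O(1/x)
\end{equation}
show that $\log\mathcal B_N(c)$ is, up to $O(1/\lambda)$, an expansion with coefficients analytic near $t=0$. (The terms in $\lambda^2\log\lambda$ cancel.) We claim that it is $\mathcal E_\lambda(t)+P(\lambda,\lambda t)$. If the $t_j$ are small and positive and all $(q_j-t_j)/q_*$ are rational, then $N$ and the $c_j$ are integers along a sequence $\lambda\to\infty$. Proposition \ref{Psep} and (\ref{reg}) give the claim at such $t$. Density and analyticity give it for all small $t$.

By Theorem \ref{T} it remains to compute $s_\omega$. For $k_\omega=1$, (\ref{s}) is unchanged by a conformal change of the metric, so we use the metric of the unit sphere. There
$$
2\kappa_\omega=\cot\theta_i+\cot\theta_j,\qquad\lambda\Delta Q=\frac M4,\qquad v_a=\frac1{\sin\theta_i},\qquad v_b=\frac1{\sin\theta_j},
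$$
each with relative error $O(N^{-2/3})$. Since $c_j/M=q_j/q_*-m_j/M+O(1/M)$, we also have
$$
v_am_i+v_bm_j=\tfrac12M(\theta_{ij}-\theta_i-\theta_j)+O(1).
$$
So $s_\omega$ is the stated argument of $F_1$, up to $O(N^{-1/3})$. \qed

Finally we adopt the normalization of \cite{FF}. The sphere has radius $R$, and $S$ carries a uniform neutralizing background of density $\rho_b=q_*N/(4\pi R^2)$. The walls are soft: the Boltzmann factor is computed for particles in $S$, and the resulting expression is integrated over the whole sphere. By the Gauss law computation above, the partition function at $\beta=2$, with the background self-energy included, is
$$
Z_N^{\rm pl}=(2\pi R)^Ne^{K_0N^2}\,\mathcal I_N(q_0N,\dots,q_{p-1}N)
$$
for a constant $K_0$.

\begin{proposition}
If the $p$ caps have $E$ points of tangency, then
\begin{align}\label{pack}
\log Z_N^{\rm pl}={}&-\frac N2\log\frac{\rho_b}{2\pi^2}+(2-p)\Big(\zeta'(-1)-\frac{\log(q_*N)}{12}\Big)+\frac1{12}\sum_j\log\frac{q_j}{q_*-q_j}\nonumber\\
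&-\frac1{12q_*}+E\log F_1(0)+O(N^{-1/3}).
\end{align}
\end{proposition}

\proof Here $M=q_*N$, and every argument of $F_1$ in Proposition \ref{Pcaps} is zero. By (\ref{EN}), the term of order $N^2$ is the exponent of the Boltzmann factor evaluated at the continuous charge distribution $N\mu$. That distribution cancels the background, so the term vanishes. By (\ref{barnes}) and Stirling's formula, the other terms of $\log\mathcal B_N$ are
$$
-\frac N2\log\frac M{2\pi}-\frac N{12M}+(2-p)\Big(\zeta'(-1)-\frac{\log M}{12}\Big)+\frac1{12}\sum_j\log\frac{c_j}{M-c_j}+O(1/N).
$$
Adding $N\log(2\pi R)$ gives (\ref{pack}). \qed

For $p=2$ and $E=0$, (\ref{pack}) reproduces the expansion in \cite[Proposition 4.1]{FF}, apart from the term $-1/(12q_*)$. That term is missing there. It comes from the correction $1/(12M)$ in Stirling's formula, which is multiplied by $N$.

\end{document}
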